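# The exact Yamada–Watanabe condition for fractional stochastic Volterra equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For stochastic Volterra equations with kernel $t^{-\alpha}$, $0<\alpha<\frac12$, we determine exactly which moduli of continuity of the diffusion coefficient guarantee pathwise uniqueness. Uniqueness holds at the critical Hölder exponent $\gamma_*=\frac1{2(1-\alpha)}$, and even beyond it. The modulus $z^{\gamma_*}\log^\ell(1/z)$ guarantees uniqueness if and only if $\ell\le\frac{(2-\alpha)(1-2\alpha)}{2(1-\alpha)^2}$.

## 1. Introduction

Fix $0<\alpha<\frac12$ and consider
$$X_t=x_0(t)+\int_0^t(t-s)^{-\alpha}b(s,X_s)\,ds+\int_0^t(t-s)^{-\alpha}\sigma(s,X_s)\,dB_s,\tag{1}$$
where $x_0,b,\sigma$ are continuous. Solutions are real-valued, continuous and adapted. Put
$$\gamma_*=\frac1{2(1-\alpha)},\qquad q=\frac{2(1-\alpha)^2}{(2-\alpha)(1-2\alpha)}.$$

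### Previous results

Mytnik and Salisbury [MS, Theorem 1.1] proved pathwise uniqueness when $\sigma$ is $\gamma$-Hölder with $\gamma>\gamma_*$ and the drift does not depend on $X$. Prömel and Scheffels [PS] allowed time-dependent coefficients and a class of state-dependent drifts, in the same range of $\gamma$.

The exponent cannot be lowered. Neuman [N] and Huber [H1] proved pathwise nonuniqueness for $\sigma(x)=\sqrt x$. Xiong and Zheng [XZ] proved it among nonnegative solutions for $\sigma(x)=x^\gamma$, $0<\gamma<\gamma_*$. Huber [H2] did so independently for $\frac12\le\gamma<\gamma_*$. He also showed that uniqueness can fail at $\gamma_*$ if the kernel is multiplied by a large enough power of a logarithm.

For the kernel $t^{-\alpha}$, both [XZ] and [H2] leave the case $\gamma=\gamma_*$ open, and [H2] conjectures that uniqueness holds there. The analogous endpoint $3/4$ for the stochastic heat equation was settled by Li, Xiong and Yang [LXY].

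### New results

A *modulus* is a continuous nondecreasing function $\rho:[0,\infty)\to[0,\infty)$, vanishing exactly at $0$, such that $\rho(z)/z$ is nonincreasing. Every nonzero concave modulus of continuity qualifies. Define
$$\mathcal I(\rho)=\int_0^1\Big(\frac{z^{\gamma_*}}{\rho(z)}\Big)^{q}\,\frac{dz}z .$$

**Theorem 1.** Let $\rho$ be a modulus with $\mathcal I(\rho)=\infty$. Suppose that for every $R$ there is $C_R$ such that, for $t,|x|,|y|\le R$,
$$|b(t,x)-b(t,y)|\le C_R|x-y|,\qquad|\sigma(t,x)-\sigma(t,y)|\le C_R\,\rho(|x-y|).$$
Then pathwise uniqueness holds for (1). If $b$ and $\sigma$ have linear growth, a strong solution exists.

**Theorem 2.** Let $\rho$ be a modulus with $\mathcal I(\rho)<\infty$. Let $\sigma=\sigma(x)$ be continuous with linear growth, with $\sigma(0)=0$ and $|\sigma(x)|\ge\rho(|x|)$ for $|x|\le1$. Let $x_0=0$ and $b(t,x)=g(t)$, with $g$ bounded and continuous. Then pathwise uniqueness fails for (1). If $\inf g>0$, it fails among nonnegative solutions. If $g=0$, uniqueness in law fails.

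A modulus is subadditive, so $x\mapsto\rho(|x|)$ has modulus $\rho$. The two theorems therefore combine as follows.

**Corollary.** For a modulus $\rho$, the following are equivalent.

1. $\mathcal I(\rho)=\infty$.
2. Pathwise uniqueness holds for (1) for every $x_0$, every Lipschitz $b$ and every $\sigma$ with modulus $\rho$.
3. The only solution of $X_t=\int_0^t(t-s)^{-\alpha}\rho(|X_s|)\,dB_s$ is $0$.
4. Nonnegative solutions of $X_t=\int_0^t(t-s)^{-\alpha}(ds+\rho(X_s)\,dB_s)$ are pathwise unique.

Taking $\rho(z)=z^{\gamma_*}$ proves the endpoint conjecture. If $\rho(z)\asymp z^{\gamma_*}\log^\ell(1/z)$ near $0$, the criterion reads $\ell\le1/q$. For example, when $\alpha=\frac14$ the modulus $z^{2/3}\log^\ell(1/z)$ guarantees uniqueness exactly for $\ell\le\frac79$.

The exponent $q$ is not an extrapolation from ordinary SDEs. The classical condition $\int_0\rho^{-2}=\infty$ of [YW] has the same form with $\gamma_*=\frac12$ and exponent $2$, whereas $q\to1$ as $\alpha\downarrow0$.

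### Method and credit

For Theorem 1, we write the difference of two solutions as $U-V+W$, with $U,V\ge0$. Because of the memory, past values of $U$ act as a positive drift. We add a control that tops this drift up to a prescribed level at every dyadic time scale. When $\mathcal I(\rho)=\infty$, a control of arbitrarily small mean keeps $U$ and $V$ far enough from $0$ to make $W$ negligible.

The feedback that damps $W$ is borrowed from generalized couplings [KS], used for Volterra equations in [Ha]. Truncating a noise quotient and using positivity of a linear equation is also the basis of [LXY].

For Theorem 2, we perturb the drift and follow rare large clusters, as in [BMP, MMP, C]. Restarted masses and events of bounded history appear in [XZ], and lower envelopes for clusters appear in [XZ, H2]. The sharp exponent comes from two matching estimates, Lemmas 6 and 8.

## 2. Preliminaries

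Put $\beta=1-\alpha$, $H=\beta-\frac12$ and $\theta=\frac\beta{1+\beta}$. Then $\gamma_*=\frac1{2\beta}$ and $q=\theta\beta/H$. Hence, for any constant $c>0$,
$$\delta(z)=\Big(\frac{cz}{\rho(z)}\Big)^{1/H}\quad\Longrightarrow\quad\Big(\frac{\delta(z)^\beta}z\Big)^\theta=c^q\Big(\frac{z^{\gamma_*}}{\rho(z)}\Big)^q.\tag2$$

Let
$$K(t)=\frac{t^{\beta-1}}{\Gamma(\beta)},\qquad L(t)=\frac{t^{-\beta}}{\Gamma(1-\beta)},\qquad\nu(t)=-L'(t)=\nu(1)\,t^{-1-\beta}.$$
Then $K*L=1$, and
$$K(t)\ge\tfrac12t^{\beta-1},\quad\int_0^tK\ge t^\beta,\quad L(t)\le t^{-\beta},\quad\int_0^tL\le2t^{1-\beta},\quad\nu(1)\le1.$$
We replace $t^{-\alpha}$ by $K$ in (1), absorbing the constant into $b$, $\sigma$ and $\rho$. We write $K*(f+a\dot B)$ for the process $\int_0^tK(t-u)(f_u\,du+a_u\,dB_u)$. A predictable process is *moderate* if each of its moments is locally bounded in time.

We use three standard facts; compare [MS, §2] and [ALP, §§2–3].

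**(S1)** If $f,a$ are moderate, or continuous and adapted, then $Z=K*(f+a\dot B)$ has a continuous version. By stochastic Fubini, it is the unique continuous process satisfying
$$(L*Z)_t=\int_0^tf\,du+\int_0^ta\,dB.$$
In the moderate case, the moments of its $C^{H/2}[0,T]$ norm are bounded in terms of the moments of $f$ and $a$.

**(S2)** Consider a system $Y=G+K*(f[Y]+a[Y]\dot B)$, with $G$ continuous and moderate. Suppose its predictable coefficients are moderate at $Y=0$, and change by at most $C(|y_t-y'_t|+\int_0^t|y-y'|)$ when $y$ is replaced by $y'$. Then Picard iteration gives a unique continuous moderate solution.

**(S3)** Suppose the data of a sequence of equations (1) converge locally uniformly, with a uniform linear growth bound. Then the solutions $X^n$ are moderate uniformly in $n$, the pairs $(X^n,B)$ are tight, and every limit solves the limiting equation. This holds jointly for several equations driven by one Brownian motion. Moreover, $\int\psi_n(X^n)\,dB$ converges jointly to $\int\psi(X)\,dB$ if continuous functions $\psi_n$ converge locally uniformly to $\psi$. These statements follow from Gronwall's lemma, (S1), and the convergence theorem for stochastic integrals [KP, Theorem 2.2].

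### Restarting and positivity

Paths vanish at negative times unless stated otherwise. For $r\le t$ put
$$M^r_t[Z]=\int_r^tL(t-u)Z_u\,du,\qquad J^r_t[Z]=\int_{-\infty}^r\nu(t-u)Z_u\,du.$$
Fubini's theorem gives the pathwise identity
$$M^r_t[Z]=(L*Z)_t-(L*Z)_r+\int_r^tJ^r_u[Z]\,du.\tag3$$
Thus $Z=K*(f+a\dot B)$ satisfies
$$M^r_t[Z]=\int_r^t\big(f_u+J^r_u[Z]\big)\,du+\int_r^ta\,dB.\tag4$$
So the past before $r$ acts as an additional drift $J^r[Z]$. Identity (4) remains true if a constant $\eta$ is added to $Z$ on the whole real line, since $J^r_u[\eta]=\eta L(u-r)$.

The next lemma is a form of the classical convexity inequality for fractional derivatives.

**Lemma 3.** Let $Z$ be continuous and adapted on $[r,T]$, with $M^r_t[Z]=\int_r^tf\,du+\int_r^ta\,dB$ and $f$ pathwise integrable. Suppose that, for some $\varepsilon>0$, $a=0$ whenever $|Z|\le\varepsilon$. Then
$$M^r_t[Z^\pm]\le\int_r^tf^\pm\,du\pm\int_r^t1_{\{\pm Z>0\}}\,a\,dB.$$

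*Proof.* Take $r=0$ and the sign $+$. Let $N=\int a\,dB$ and $\tilde N=\int1_{\{Z>0\}}a\,dB$.

If $y$ is Lipschitz and vanishes on $(-\infty,0]$, then
$$(L*y)'_t=\int_0^\infty(y_t-y_{t-s})\,\nu(s)\,ds.$$
By convexity, $(L*y^+)'\le1_{\{y>0\}}(L*y)'$. For $y_t=h^{-1}\int_{t-h}^tZ$ this gives
$$(L*y^+)'_t\le\frac1h\int_{t-h}^tf^++1_{\{y_t>0\}}\frac{N_t-N_{t-h}}h.$$

Let $h$ be small, depending on the path. On each window $[t-h,t]\cap[0,T]$, one of $Z>0$, $Z<0$, $|Z|\le\varepsilon$ then holds throughout. A continuous local martingale is constant on intervals where its bracket is constant. So in all three cases the last term equals $(\tilde N_t-\tilde N_{t-h})/h$. Integrate in $t$ and let $h\to0$. ∎

**Lemma 4.** Let $Y$ be continuous and moderate on $[r,T]$. Suppose $M^r_t[Y]=\int_r^tF\,du+\int_r^t\kappa Y\,dB$, with $F\ge0$ and $\kappa$ bounded and predictable. Then $Y\ge0$.

*Proof.* Take $r=0$ and $G=Y-K*(\kappa Y\dot B)$, so that $L*G=\int F$. Let $\psi_\varepsilon(y)=\operatorname{sgn}(y)(|y|-\varepsilon)^+$, and solve
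$$Y^\varepsilon=G+K*(\kappa\psi_\varepsilon(Y^\varepsilon)\dot B).$$
By Lemma 3, the nonnegative process $L*(Y^\varepsilon)^-$ is bounded above by a martingale of mean zero. Hence $Y^\varepsilon\ge0$. Gronwall's lemma gives $Y^\varepsilon_t\to Y_t$ in $L^2$. ∎

## 3. Uniqueness

Theorem 1 follows from an $L^1$ estimate.

**Proposition 5.** Let $\rho$ be a modulus with $\mathcal I(\rho)=\infty$. Let $Z=K*(f+a\dot B)$, with $f,a$ moderate and $|a|\le\rho(|Z|)$. Then, for all $t$,
$$\mathbb EZ_t^\pm\le\int_0^tK(t-u)\,\mathbb Ef_u^\pm\,du.$$

*Proof of Theorem 1.* Let $X,X'$ be two solutions, and let $\tau=R\wedge\inf\{t:|X_t|\vee|X'_t|\ge R\}$. Let $f$ and $a$ be the differences of their drift and diffusion coefficients, multiplied by $1_{(0,\tau]}$.

By (S1), $Z=K*(f+a\dot B)$ equals $X-X'$ on $[0,\tau]$. Hence $|f|\le C_R|Z|$ and $|a|\le C_R\rho(|Z|)$ at all times. Proposition 5 gives $\mathbb E|Z|\le C_R\,K*\mathbb E|Z|$, so $Z=0$. Letting $R\to\infty$ proves uniqueness.

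For existence, solve equations with Lipschitz approximations of the coefficients, driven by a given $B$. By (S3) and uniqueness, every joint limit of two subsequences is carried by the diagonal. The solutions therefore converge in probability [GK, Lemma 1.1], and the limit is a strong solution. ∎

In the rest of this section, $C$ depends only on $\beta$, and $c_0>0$ is a sufficiently small constant depending only on $\beta$. Put $\omega(z)=\rho(z)/z$. This function is nonincreasing, and
$$\rho(y)\le\omega(z)(z+y)\qquad(y\ge0,\ z>0).\tag5$$

### 3.1 Growth under a constant drift

**Lemma 6.** Let $Y=K*(\Phi+A\dot B)$ be nonnegative and moderate, where $\Phi>0$ is $\mathcal F_0$-measurable and $|A|\le2\rho(Y)$. Let $s>0$ and $0<x\le\frac12$. The following hold conditionally on $\mathcal F_0$.

(a) If $(xs)^H\omega(\Phi s^\beta/x)\le c_0$, then
$$\xi:=1\wedge\frac1{\Phi s^{1+\beta}}\int_0^sY\qquad\text{satisfies}\qquad\mathbb E\xi\ge\frac{x^\beta}{128}.$$

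(b) If $s^H\omega(\Phi s^\beta)\le c_0$, then $\mathbb P(Y_s\le\Phi s^\beta/2)\le Cs^{2H}\omega(\Phi s^\beta)^2$.

*Proof.* (a) Put
$$\delta=xs,\qquad z=\Phi s^\beta/x,\qquad m=z\delta^{1-\beta}=\Phi s\,x^{-\beta}.$$
Let $N=\int A\,dB$ and $M=L*Y$. Then $M_v=\Phi v+N_v\ge0$ and $\int_0^vY=(K*M)_v$. Let $\tau=\frac s2\wedge\inf\{v:M_v=m\}$ and $\pi=\mathbb P(M_\tau=m)$.

*Case 1: $\pi\le x^\beta/16$.* For $v\in[s/4,s/2]$,
$$\frac{\Phi s}8\le\Phi v(1-\pi)\le\mathbb EM_{v\wedge\tau}\le m\pi+\mathbb E[M_v;\,v\le\tau].$$
Since $m\pi\le\Phi s/16$, the variable $S=\int_0^\tau M$ has $\mathbb ES\ge\Phi s^2/64$. Also $\int_0^sY\ge K(s)S$ and $S\le ms=\Phi s^2x^{-\beta}$. Hence $\xi\ge x^\beta S/(2\Phi s^2)$, which gives the claim.

*Case 2: $\pi>x^\beta/16$.* Condition on $\mathcal F_\tau$, on the event $M_\tau=m$. By (4), the process $Y$ restarted at $\tau$ is the convolution of $K$ with $\Phi+J^\tau[Y]+A\dot B$. We have $\int_\tau^\infty J^\tau_u[Y]\,du=m$ and $\Phi\delta\le m$.

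Let $Q=\mathbb E[\int_\tau^{\tau+\delta}A^2\mid\mathcal F_\tau]<\infty$. Young's inequality and the Itô isometry give
$$\mathbb E\Big[\int_\tau^{\tau+\delta}Y^2\,\Big|\,\mathcal F_\tau\Big]\le C\delta^{2H}(m^2+Q).$$
By (5) and $z^2\delta=m^2\delta^{2H}$, it follows that $Q\le Cc_0^2(m^2+Q)$. For small $c_0$ this gives $Q\le m^2/8$.

By Doob's inequality, with conditional probability at least $\frac12$ we have $M\ge m/2$ on $[\tau,\tau+\delta]$. In that event,
$$\int_0^sY\ge(K*M)_{\tau+\delta}\ge\tfrac12m\delta^\beta=\tfrac12\Phi s^{1+\beta}.$$
Thus $\mathbb E\xi\ge\pi/4\ge x^\beta/64$.

(b) Put $z=\Phi s^\beta$ and $S=\sup_{v\le s}\mathbb EY_v^2$. By (5), $S\le Cz^2+Cc_0^2(z^2+S)$, so $S\le Cz^2$. Hence $\operatorname{Var}Y_s\le Cs^{2H}\omega(z)^2z^2$. Since $\mathbb EY_s\ge z$, Chebyshev's inequality gives the claim. ∎

### 3.2 The drift levels

Set
$$s_k=2^{-k},\qquad c_1=\nu(2)/512,\qquad p=5+2\beta/H.$$
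Fix $\phi_0\in(0,1]$. Given $\phi_k$, let $x_k$ be the largest $x\in(0,\frac12]$ such that
$$(xs_{k+1})^H\,\omega(\phi_ks_{k+1}^\beta/x)\le c_0.\tag6$$
It exists because the left side is continuous and increasing in $x$, and tends to $0$ as $x\to0$. Put
$$\phi_{k+1}=\phi_k\,(1+c_1x_k^\beta/p).$$
Note that $1<\phi_{k+1}/\phi_k\le\frac54<2^\beta$.

The following lemma is the only place where the integral condition is used.

**Lemma 7.** If $\mathcal I(\rho)=\infty$, then $x_k=\frac12$ for infinitely many $k$. In particular, $\phi_k\to\infty$.

*Proof.* Suppose $x_k<\frac12$ for all $k\ge k_0$. Then equality holds in (6) for these $k$. Let $\delta(z)=(c_0/\omega(z))^{1/H}$, a nondecreasing function, and let $z_k=\phi_ks_{k+1}^\beta/x_k$. Then
$$\delta(z_k)=x_ks_{k+1},\qquad z_k\delta(z_k)=\phi_ks_{k+1}^{1+\beta}.$$
Consecutive terms of the last sequence have ratio in $[\frac14,\frac12]$. Hence $z_k\downarrow0$ and $z_{k+1}\ge z_k/4$. Therefore
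$$\int_{z_{k+1}}^{z_k}\Big(\frac{\delta(z)^\beta}z\Big)^\theta\frac{dz}z\le C\Big(\frac{\delta(z_k)^\beta}{z_k}\Big)^\theta=Cx_k^\beta\phi_k^{-\theta}\le C\big(\phi_k^{-\theta}-\phi_{k+1}^{-\theta}\big).$$
Summing over $k$ and using (2) gives $\mathcal I(\rho)<\infty$, a contradiction. ∎

### 3.3 Proof of Proposition 5

By shifting time and prefixing an independent Brownian path to $B$, we may assume $f=a=Z=0$ on $[0,1]$. Fix a large $n$ with $x_n=\frac12$, and put
$$\varepsilon=2\phi_ns_{n+1}^\beta,\qquad\lambda=s_{n+1}^{-\beta}.$$
Then, using (6),
$$\lambda\varepsilon=2\phi_n,\qquad s_{n+1}^H\,\omega(\varepsilon)\le2c_0.\tag7$$

**Step 1: the decomposition.** For a path $y$, define the control
$$R_t[y]=\max_{0\le k\le n}\big(\phi_k-J^{t-s_k}_t[y]\big)^+.$$
For a real number $y$, put
$$\chi_t(y)=1\wedge\frac{2y^+}{|Z_t|\vee\varepsilon}.$$
Let $\eta=\Gamma(1-\beta)\phi_0$. Set $U=V=\eta$ at negative times, and solve
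$$\begin{aligned}U&=\eta+K*\big(f^++R[U]+R[V]+\lambda W^++A^U\dot B\big),\\V&=\eta+K*\big(f^-+R[U]+R[V]+\lambda W^-+A^V\dot B\big),\end{aligned}\tag8$$
where
$$W=Z-U+V,\qquad A^U=a1_{\{Z>0\}}\chi(U),\qquad A^V=-a1_{\{Z<0\}}\chi(V).$$

The map $y\mapsto a\chi(y)$ vanishes at $0$ and has Lipschitz constant at most $2\omega(\varepsilon)$. So (S2) applies, and Lemma 4 gives $U,V\ge0$. The two monotonicity properties of a modulus give
$$|A^U|\le\rho(2U)\le2\rho(U),\qquad|A^V|\le2\rho(V).$$
Since $\eta L(s_k)=\phi_02^{k\beta}\ge\phi_k$, on $[0,1]$ we have $U=V=\eta$ and $R[U]=R[V]=W=0$.

Steps 2–4 concern $U$, and apply equally to $V$. Fix $t\ge1$ and put
$$j_k=J^{t-s_k}_t[U],\qquad\Phi_k=j_k\vee\phi_k,\qquad\Psi_k=j_k+\phi_k\le2\Phi_k.$$
These variables are $\mathcal F_{t-s_k}$-measurable and nondecreasing in $k$.

**Step 2: comparison with a constant drift.** Let $k\le n$ and $t-s_k\le r<u\le t$. Since $U\ge0$ and $\nu$ is decreasing,
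$$J^r_u[U]\ge j_k,\qquad R_u[U]+J^r_u[U]\ge R_u[U]+J^{u-s_k}_u[U]\ge\phi_k.$$
So when $U$ is restarted at $r$ as in (4), its drift is at least $\Phi_k$ up to time $t$.

Write $A^U=\kappa U$, with $\kappa=0$ where $U=0$. The process $\kappa$ is bounded. For an $\mathcal F_r$-measurable $\Phi\in(0,\Phi_k]$, solve the linear equation
$$Y_v=\int_r^vK(v-u)(\Phi\,du+\kappa_uY_u\,dB_u),\qquad r\le v\le t.$$
Lemma 4, applied to $Y$ and to $U-Y$, gives $0\le Y\le U$. Where $Y>0$, we have $|\kappa|Y\le2\omega(U)Y\le2\rho(Y)$. Thus Lemma 6 applies to this minorant of $U$, conditionally on $\mathcal F_r$.

**Step 3: the control has small mean.** For $k<n$, use Step 2 with $r=t-s_k$ and $\Phi=\Phi_k$. Since $\Phi_k\ge\phi_k$, condition (6) allows us to apply Lemma 6(a) with $s=s_{k+1}$ and $x=x_k$. We obtain $\xi_k\in[0,1]$ with $\mathbb E[\xi_k\mid\mathcal F_{t-s_k}]\ge x_k^\beta/128$ and
$$j_{k+1}-j_k\ge\nu(s_k)\int_{t-s_k}^{t-s_{k+1}}U\ge\nu(2)\,\Phi_k\,\xi_k.$$
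Hence $\Psi_{k+1}\ge\Psi_k(1+\nu(2)\xi_k/2)$. Since $(1+y)^{-1}\le1-y/2$ on $[0,1]$,
$$\mathbb E[\Psi_{k+1}^{-1}\mid\mathcal F_{t-s_k}]\le\Psi_k^{-1}(1-c_1x_k^\beta)\le\Psi_k^{-1}(\phi_k/\phi_{k+1})^p.$$
As $\Psi_0\ge\phi_0$, induction gives
$$\mathbb E\Psi_k^{-1}\le\phi_0^{p-1}\phi_k^{-p}\qquad(0\le k\le n).\tag9$$

Because $j_k$ is nondecreasing,
$$R_t[U]\le\phi_0+\sum_{k<n}(\phi_{k+1}-\phi_k)\,1_{\{j_k<\phi_{k+1}\}}.$$
By (9),
$$\mathbb P(j_k<\phi_{k+1})\le\mathbb P(\Psi_k\le3\phi_k)\le3\Big(\frac{\phi_0}{\phi_k}\Big)^{p-1}\le\frac{4\phi_0^2}{\phi_k\phi_{k+1}}.$$
The resulting sum telescopes, and so
$$\mathbb ER_t[U]\le5\phi_0.\tag{10}$$

**Step 4: $U$ is rarely small.** Put
$$s=\phi_n^{-2/H}s_{n+1},\qquad\Phi^*=\varepsilon s^{-\beta}=2\phi_n^{1+2\beta/H}.$$
By (9) and the choice of $p$,
$$\mathbb P(\Phi_n<\Phi^*)\le2\Phi^*\,\mathbb E\Psi_n^{-1}\le4\phi_n^{-4}.$$
For large $n$ we have $s\le s_n$, and (7) gives $s^H\omega(\Phi^*s^\beta)\le2c_0\phi_n^{-2}\le c_0$. Use Step 2 with $k=n$, $r=t-s$ and $\Phi=\Phi^*\wedge\Phi_n$. Applying Lemma 6(b) on $\{\Phi_n\ge\Phi^*\}$, we get
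$$\mathbb P(U_t\le\varepsilon/2)\le C\phi_n^{-4}.\tag{11}$$

**Step 5: $W$ is negligible.** By (8), $W=K*(-\lambda W+A^W\dot B)$, where
$$A^W=a1_{\{Z>0\}}(1-\chi(U))+a1_{\{Z<0\}}(1-\chi(V)).$$
Suppose $Z>0$ and $A^W\ne0$, so that $2U<Z\vee\varepsilon$.

- If $Z\le\varepsilon$, then $U<\varepsilon/2$ and $|A^W|\le\varepsilon\omega(\varepsilon)$.
- If $Z>\varepsilon$, then $W\ge Z-U>Z/2$, so $|A^W|\le\omega(\varepsilon)Z\le2\omega(\varepsilon)|W|$.

The case $Z<0$ is symmetric. Thus
$$|A^W|\le\omega(\varepsilon)\big(\varepsilon1_{\{U\wedge V\le\varepsilon/2\}}+2|W|\big).$$

Let $K_\lambda$ be the resolvent kernel with Laplace transform $(\zeta^\beta+\lambda)^{-1}$. Then $W=K_\lambda*(A^W\dot B)$. By Plancherel's theorem,
$$\|K_\lambda\|^2_{L^2(0,\infty)}=C\lambda^{-2H/\beta}=Cs_{n+1}^{2H}.$$
For $T\ge1$, the Itô isometry, (7) and (11) now give
$$\mathbb E\int_0^TW^2\le Cc_0^2\Big(\varepsilon^2T\phi_n^{-4}+\mathbb E\int_0^TW^2\Big).$$
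For small $c_0$ the last term can be absorbed. Since $\lambda\varepsilon=2\phi_n$,
$$\lambda^2\,\mathbb E\int_0^TW^2\le CT\phi_n^{-2}.\tag{12}$$

**Conclusion.** We have $Z^+\le U+|W|$. Taking expectations in (8) and using (10),
$$\mathbb EZ^+\le\eta+K*(\mathbb Ef^++10\phi_0)+\lambda K*\mathbb E|W|+\mathbb E|W|.$$
Let $n\to\infty$ along the indices given by Lemma 7. By (12), the last two terms tend to $0$ in $L^1(0,T)$. Then let $\phi_0\to0$, so that also $\eta\to0$. This proves the bound on $\mathbb EZ_t^+$ for almost every $t$, and hence for every $t$ by continuity. The bound for $Z^-$ is symmetric. ∎

## 4. Nonuniqueness

Assume the hypotheses of Theorem 2. Constants $C$ may now depend on $\beta,\rho,\sigma,g$, but not on the parameters $T,h,i$ below.

### 4.1 Reductions

If $0<\inf g<1$, divide the equation by $\inf g$. This preserves the hypotheses, so we may assume $g\ge1$ whenever $\inf g>0$.

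Next we regularize $\rho$. Fix $e>0$ with $\gamma_*-e\ge\frac12$ and $\gamma':=\gamma_*+e<1$. Let $u(z)=z^{\gamma_*}/\rho(z)$, and define $\tilde u$ on $(0,\infty)$ by
$$\tilde u(z)^q=C\int_0^1u(y)^q\Big(\frac zy\wedge\frac yz\Big)^{eq}\frac{dy}y.$$
Since $u(y)\ge u(z)/2$ for $y\in[z/2,z]$, a large $C$ gives $\tilde u\ge u$ on $(0,1]$. By Fubini's theorem, $\int_0^\infty\tilde u^q\,dz/z<\infty$. Also $z^e\tilde u$ is nondecreasing and $z^{-e}\tilde u$ is nonincreasing.

Only a lower bound on $|\sigma|$ is assumed, so we may replace $\rho$ by $z^{\gamma_*}/\tilde u$. Then
$$\rho(z)/z^{1/2}\text{ is nondecreasing},\qquad\rho(z)/z^{\gamma'}\text{ is nonincreasing}.\tag{13}$$

Put $\delta(z)=(cz/\rho(z))^{1/H}$ with $c^2=16/(1-\gamma')$. By (13),
$$32\int_0^z\frac{y\,dy}{\rho(y)^2}\le\delta(z)^{2H}.\tag{14}$$
For $s>0$, let $z(s)$ solve $z\delta(z)=s^{1+\beta}$, and put
$$w(s)=\Big(\frac{\delta(z(s))}s\Big)^\beta=\Big(\frac{\delta(z(s))^\beta}{z(s)}\Big)^\theta,\qquad\mathcal W(T)=\int_0^Tw(s)\frac{ds}s.$$
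By (13), $\log z(s)$ is a bi-Lipschitz function of $\log s$, and $\log w(s)$ is a Lipschitz function of $\log s$. Hence (2) and $\mathcal I(\rho)<\infty$ give
$$\lim_{T\downarrow0}\mathcal W(T)=0,\qquad\sum_{k\ge0}w(2^{-k}t)\le C\,\mathcal W(T)\quad(0<t\le T).\tag{15}$$

### 4.2 An upper bound matching Lemma 6(a)

**Lemma 8.** Let $Y\ge0$ be continuous and adapted, with $L*Y=F-A+N$. Here $F,A$ are continuous, adapted and nondecreasing, $N$ is a continuous square-integrable martingale, and all three start at $0$. Let $\tau$ be a bounded stopping time such that $d\langle N\rangle\ge\rho(Y)^2dt$ on $[0,\tau]$. Then, for every $s>0$,
$$\mathbb E\Big[1\wedge s^{-1-\beta}\int_0^\tau Y\Big]\le2\,\frac{w(s)}s\,\mathbb EF_\tau.$$

*Proof.* Put $z=z(s)$, $\delta=\delta(z)$ and $m=z\delta^{1-\beta}$, so that
$$1/m=\delta^\beta s^{-1-\beta}=w(s)/s.$$
Let $\tau'=\tau\wedge\inf\{t:(L*Y)_t=m\}$. Optional stopping gives $\mathbb P(\tau'<\tau)\le\mathbb EF_\tau/m$. It therefore suffices to prove
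$$S:=\mathbb E\int_0^{\tau'}Y\le\delta^\beta\,\mathbb EF_\tau.$$
Note that $S<\infty$, since $\int_0^tY=(K*L*Y)_t$ and $L*Y\le m$ up to $\tau'$.

Let $P=(L-L(\delta))^+*Y$. Then $0\le P\le m$ up to $\tau'$. Differentiating $(L\wedge L(\delta))*Y$ shows that
$$P_t=F_t+F'_t-A_t-L(\delta)\int_0^tY+N_t,$$
where
$$F'_t:=\int_0^t\!\!\int_\delta^\infty\nu(v)Y_{u-v}\,dv\,du\le\delta^{-\beta}\int_0^tY.$$
Tanaka's formula for $P\wedge y\ge0$ bounds the expected local time of $P$ at any level $y>0$, up to time $\tau'$, by $2(\mathbb EF_\tau+\delta^{-\beta}S)$.

Put $\bar Y=P/(4\delta^{1-\beta})$. Since $\int_0^\delta L\le2\delta^{1-\beta}$, we have $\int_0^t\bar Y\le\frac12\int_0^tY$. For $t>0$, $Y_t>0$ implies $\bar Y_t>0$. As $y/\rho(y)^2$ is nonincreasing,
$$Y\le\bar Y+1_{\{\bar Y>0\}}\frac{\bar Y}{\rho(\bar Y)^2}\,\rho(Y)^2.$$
Integrate, and use the occupation times formula for $P$ together with (14):
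$$\frac S2\le2\big(\mathbb EF_\tau+\delta^{-\beta}S\big)\cdot4\delta^{1-\beta}\int_0^{z/4}\frac{y\,dy}{\rho(y)^2}\le\frac14\big(\delta^\beta\,\mathbb EF_\tau+S\big).$$
Thus $S\le\delta^\beta\,\mathbb EF_\tau$. ∎

### 4.3 Proof of Theorem 2

Let $0<h\le T\le1$, where $T$ will be fixed small. Let $f_h=1$ on the intervals $[2ih,(2i+1)h)$, $i\ge0$, and $f_h=-1$ elsewhere. Then $K*f_h\to0$ locally uniformly as $h\to0$. Put $G=1+\sup|g|$.

**Step 1: approximate solutions.** There exist processes $X,X'$, driven by one Brownian motion, such that
$$X=K*(g+f_h+\sigma(X)\dot B),\qquad X'=K*(g+\sigma(X')\dot B),$$
and such that, for $\Xi\in\{X,X'\}$,
$$t\mapsto Gt+\int_0^t\operatorname{sgn}(\Xi)\sigma(\Xi)\,dB-(L*|\Xi|)_t\quad\text{is nondecreasing}.\tag{16}$$
If $g\ge1$, both can be taken nonnegative.

To see this, approximate $\sigma$ locally uniformly, with uniform linear growth, by Lipschitz functions vanishing near $0$. For these coefficients, (16) follows from (3), (4) and Lemma 3, applied at all rational $r$. When $g\ge1$, nonnegativity follows from Lemma 4. Both properties pass to the limit by (S3), since $\operatorname{sgn}(x)\sigma(x)$ is continuous.

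Put
$$Y=|X|+|X'|,\qquad D=X-X',\qquad\zeta=\inf\{t:Y_t=1\}.$$
Since $Y_0=0$, the uniform Hölder moment bounds give
$$\mathbb P(\zeta\le2T)\le CT^2.\tag{17}$$

By (3) and (16), Lemma 8 applies to $|X|$ and to $|X'|$ restarted at any fixed time $r$. Adding the two bounds, we obtain, for bounded stopping times $\tau$ with $r\le\tau\le r\vee\zeta$,
$$\mathbb E\Big[1\wedge s^{-1-\beta}\int_r^\tau Y\Big]\le2\,\frac{w(s)}s\,\mathbb E\int_r^\tau\big(2G+J^r_u[Y]\big)\,du.\tag{18}$$

**Step 2: the drift due to the past is usually small.** Let
$$Q_t=\{t<\zeta,\ J^t_t[Y]\le\tfrac12\}.$$
We claim that, for small $T$,
$$\mathbb P(Q_t)\ge\tfrac12\qquad(0\le t\le T).\tag{19}$$

This is clear for $t=0$. For $t>0$, let $\tau=t\wedge\zeta\wedge\inf\{v<t:J^v_t[Y]\ge\frac12\}$. Then $J^\tau_t[Y]\le\frac12$, with equality on $\{t<\zeta\}\setminus Q_t$. Put
$$s_k=2^{-k}t,\qquad I_k=[t-s_k,t-s_{k+1}],\qquad\xi_k=1\wedge s_k^{-1-\beta}\int_{I_k\cap[0,\tau]}Y.$$
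For $0\le r\le t-s_k$, apply (18) to $\tau\vee r$ with $s=s_k$:
$$\mathbb E\xi_k\le2\frac{w(s_k)}{s_k}\Big(2G(t-r)+\mathbb E\int_0^{r\wedge\tau}\big(L(r-v)-L(t-v)\big)Y_v\,dv\Big).$$

For $k=0$, take $r=0$. For $k\ge1$, average over $r\in I_{k-1}$ and use
$$\frac1{s_k}\int_{I_{k-1}}1_{\{v<r\}}\big(L(r-v)-L(t-v)\big)\,dr\le Cs_k\,\nu(t-v).$$
Indeed, if $t-v\le4s_k$, the left side is at most $s_k^{-1}\int_0^{4s_k}L=Cs_k^{-\beta}$. Otherwise it is at most $2s_k\,\nu((t-v)/2)$.

Since $J^\tau_t[Y]\le\frac12$, we conclude that $\mathbb E\xi_k\le Cw(s_k)$. Also $J^\tau_t[Y]\le C\sum_k\xi_k$. By (15) and Markov's inequality,
$$\mathbb P(\{t<\zeta\}\setminus Q_t)\le C\,\mathcal W(T).$$
Together with (17), this proves (19).

**Step 3: separation starts with probability of order $h$.** Fix $r=t_i:=2ih\le T$. Write
$$\mathbb P_i=\mathbb P(\,\cdot\mid Q_r),\qquad\zeta'=\zeta-r,\qquad M_v=M^r_{r+v}[D].$$
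On $Q_r$ we have $|J^r_u[D]|\le J^r_u[Y]\le\frac12$ for $u>r$. By (4), under $\mathbb P_i$ the process $M$ is a martingale plus a drift. The drift rate is at least $\frac12$ on $(0,h)$, and at least $-\frac32$ afterwards.

For a bounded stopping time $\tau\le\zeta'$ of the shifted filtration, apply (18) to the time equal to $r+\tau$ on $Q_r$ and to $r$ elsewhere. This gives
$$\mathbb E_i\Big[1\wedge s^{-1-\beta}\int_r^{r+\tau}Y\Big]\le C\,\frac{w(s)}s\,\mathbb E_i\tau.\tag{20}$$

Since $M_u^+\le M^r_{r+u}[Y]$ and $K*L=1$,
$$\int_r^{r+v}Y\ge K(v)\int_0^vM_u^+\,du.\tag{21}$$
Put $\Lambda=6/\nu(1)$. If $M_u\ge\Lambda u$ on $[v/2,v]$, the right side of (21) is at least $\Lambda v^{1+\beta}/6$. Therefore
$$M_u\ge\Lambda u\text{ on }[v/2,v]\quad\Longrightarrow\quad\int_r^{r+v}Y\ge v^{1+\beta}\ \text{ and }\ J^{r+v}_{r+v}[Y]\ge1.\tag{22}$$

Also by (21),
$$\frac1h\int_0^{h\wedge\zeta'}(M_v^+\wedge\Lambda h)\,dv\le Ch\Big(1\wedge h^{-1-\beta}\int_r^{r+(h\wedge\zeta')}Y\Big).$$
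So by (20) there is a deterministic $v_0\in[h/4,h/2]$ with
$$\mathbb E_i[M_{v_0}^+\wedge\Lambda h;\ v_0<\zeta']\le Ch\,w(h)\le Ch\,\mathcal W(T).\tag{23}$$

Define
$$\tau=T\wedge\zeta'\wedge\inf\{v\ge v_0:M_v\le\Lambda v\},\qquad S_i=Q_r\cap\{\tau=T\wedge\zeta'\}.$$
By (23), $\mathbb P_i(\tau>v_0)\le C\mathcal W(T)$. By (22) and (20),
$$\mathbb P_i(\tau>v)\le C\,\frac{w(v)}v\,\mathbb E_i\tau\qquad(h\le v\le T).$$
Integrating gives $\mathbb E_i(\tau-h)^+\le C\mathcal W(T)\,\mathbb E_i\tau$. For small $T$ this implies $\mathbb E_i\tau\le2h$, and then
$$\mathbb E_i(\tau-h)^++\mathbb E_i[\tau;\tau>v_0]\le Ch\,\mathcal W(T).\tag{24}$$

We now bound $\mathbb E_iM_\tau$ from both sides. Off $S_i$ we have $\tau\ge v_0\ge h/4$. Optional stopping and (24) give
$$\mathbb E_iM_\tau\ge\tfrac12\mathbb E_i(\tau\wedge h)-\tfrac32\mathbb E_i(\tau-h)^+\ge\frac h8\big(1-\mathbb P_i(S_i)\big)-Ch\,\mathcal W(T).$$
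For the upper bound there are three cases.

- On $S_i$, we have $M_\tau\le\int_0^1L\le2$, since $|D|\le1$ up to $\zeta$.
- Off $S_i$ with $\tau=v_0$, we have $v_0<\zeta'$ and $M_\tau\le M_{v_0}^+\wedge\Lambda h$.
- Off $S_i$ with $\tau>v_0$, we have $M_\tau=\Lambda\tau$.

By (23) and (24),
$$\mathbb E_iM_\tau\le2\,\mathbb P_i(S_i)+Ch\,\mathcal W(T).$$
For small $T$ the two bounds give $\mathbb P_i(S_i)\ge h/48$. By (19), $\mathbb P(S_i)\ge h/96$.

**Step 4: conclusion.** The events $S_i$ with $t_i\le T$ are disjoint. Indeed, let $i<j$, and suppose that $S_i$ occurs and $t_j<\zeta$. Then $v=t_j-t_i$ lies in $[2h,\tau]$. So (22) gives $J^{t_j}_{t_j}[Y]\ge1$, which excludes $Q_{t_j}$.

There are at least $T/(2h)$ such events, so their union has probability at least $T/192$. On $S_i\cap\{\zeta>2T\}$ we have $M_T\ge\Lambda T$, and hence $\sup_{[0,2T]}|D|\ge\Lambda T/2\ge T$. By (17), we can fix $T$ so small that
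$$\mathbb P\Big(\sup_{[0,2T]}|X-X'|\ge T\Big)\ge\frac T{400}\qquad\text{for all }h\le T.$$

Let $h\to0$ and apply (S3). Since $K*f_h\to0$, every limit point consists of two solutions of
$$X=K*(g+\sigma(X)\dot B)$$
driven by the same Brownian motion. The event above is closed in path space, so the lower bound persists. Thus pathwise uniqueness fails.

If $\inf g>0$, both solutions are nonnegative. If $g=0$, at least one of them is nonzero with positive probability, while $0$ is also a solution. So uniqueness in law fails. ∎
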